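# The spectra of magnetic graphene and of the critical almost Mathieu operator have Hausdorff dimension uniformly below 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $d<1/2$ such that, for every irrational flux, the spectrum of graphene in a constant magnetic field has Hausdorff dimension at most $d$. The same holds for the critical almost Mathieu operator. For that operator $d$ also bounds the upper box dimension for almost every frequency and for the golden mean. The best previous bound in each case was $1/2$.

## 1. Results

Let $\alpha$ be irrational, with continued fraction convergents $p_n/q_n$ and $q_0=1$. Put $\Phi=2\pi\alpha$. We consider three sets:

1. the spectrum $\sigma^\Phi$ of the hexagonal quantum graph of [BHJ], with flux $\Phi$ and any real symmetric $L^2$ edge potential;
2. the spectrum of the honeycomb tight-binding operator $Q_\Lambda(\Phi)$ of [BHJ];
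3. the spectrum of the critical almost Mathieu operator $\psi_{j+1}+\psi_{j-1}+2\cos 2\pi(x+j\alpha)\psi_j$.

**Previous results.** Becker, Han and Jitomirskaya [BHJ] proved that the continuous part of $\sigma^\Phi$ is a Cantor set of measure zero. Following Last [L], they showed that $\dim_H\sigma^\Phi\le 1/2$ for generic $\Phi$. Becker, Jitomirskaya and Krasovsky [BJK1] proved $\dim_H\le1/2$ for every irrational $\alpha$, both for graphene and for the critical almost Mathieu operator. In [BJK2] they treated all extended Harper operators with spectrum of measure zero. They obtained finite $\frac12$-dimensional Hausdorff measure, and upper box dimension at most $1/2$ when
$$\log q_{n+1}/\log q_n\to1. \tag{R}$$
Condition (R) holds for almost every $\alpha$ and for all $\alpha$ of bounded type.

For the almost Mathieu operator, dimension below $1/2$ was known only for certain null sets of frequencies with large partial quotients ([LS], [ALSZ], and a sequel to [HLQZ] described in [QW]). Positive dimension was known for a dense set of frequencies [HLQZ] and for almost every frequency [QW]. Wilkinson and Austin [WA] found the numerical value $0.498$ at the golden mean and conjectured that the box dimension is always below $1/2$. This fails for exponentially Liouville frequencies, where the packing dimension is $1$ [JZ].

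**Theorem 1.** There is an absolute constant $d<1/2$ such that the following hold for every irrational $\alpha$ and each of the three sets $S$ above.

- (a) $\dim_H S\le d$.
- (b) Under (R), the packing dimension of $S$ is at most $d$. In case 3, also $\overline{\dim}_BS\le d$.
- (c) If $\alpha$ is of bounded type, then $\dim_HS>0$.

Thus the Hausdorff dimension never equals $1/2$, and the Wilkinson–Austin inequality holds at the golden mean and almost everywhere. We do not compute $d$; the numerics suggest that it cannot be below about $0.498$.

**Method.** To each energy and each $q_n$ we attach an interval whose density of states mass is comparable to $1/q_n$ (§4). We then prove a *local* bound on the total length of these intervals (§5). It shows that the sum of the square roots of their lengths cannot grow by more than a constant factor. This sum decreases across a long run of bounded partial quotients (§6) and across one large partial quotient (§7).

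The use of a zero of the hopping coefficient comes from [BHJ, BJK1], and the chiral gauge from [BJK1]. We also use Aubry duality and the weights of Combes and Thomas [CT]. The gap-edge argument in §6 is inspired by Tolsa's work [T] on harmonic measure on subsets of a line.

## 2. A class of Jacobi matrices

Throughout, $c,C$ denote positive absolute constants, and subscripts indicate additional dependence.

On $\ell^2(\mathbb Z)$ put $(U\psi)_j=e^{2\pi i(x+j\alpha)}\psi_j$ and $(V\psi)_j=\psi_{j+1}$, so that $VU=e^{2\pi i\alpha}UV$. Let $W_{jk}=e^{\pi ijk\alpha}U^jV^k$ and
$$H_x=\sum_{|j|,|k|\le1}h_{jk}W_{jk},\qquad h_{-j,-k}=h_{kj}=\overline{h_{jk}} .$$
This operator is entire in $x$. For real $x$ it is a self-adjoint Jacobi matrix with $H_x(j,j+1)=b_j:=b(x+j\alpha)$, where $b$ is a trigonometric polynomial. Call $H$ *admissible* if $b\not\equiv0$ and $b$ has a real zero.

Any two pairs of unitaries satisfying the same irrational commutation relation generate canonically isomorphic C\*-algebras [D, Ch. VI]. In particular, $\Sigma=\sigma(H_x)$ and $\|H\|=\|H_x\|$ do not depend on real $x$. Let $\mu$ be the density of states measure, defined by $\int f\,d\mu=\int_0^1f(H_x)(0,0)\,dx$. Its support is $\Sigma$.

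**Theorem 2.** There is an absolute $\beta>0$ such that, for every irrational $\alpha$, admissible $H$ and $n\ge0$, the set $\Sigma$ is covered by at most $Cq_n$ intervals $J$ with
$$\sum|J|^{1/2}\le C\|H\|^{1/2}q_n^{-\beta}.$$
With $d=1/(2+2\beta)$ we have $\dim_H\Sigma\le d$, and $\overline{\dim}_B\Sigma\le d$ under (R). For $\alpha$ of bounded type, $\mu$ is Hölder continuous and $\dim_H\Sigma>0$.

*Proof of Theorem 1 from Theorem 2.* The operator
$$H=U+U^{-1}+V+V^{-1}+U^{-1}V+V^{-1}U$$
is admissible, with $b(x)=1+e^{-2\pi ix}$ and $\Sigma\subset[-3,6]$. By [BHJ, Lemmas 4.1 and 5.2],
$$\sigma(Q_\Lambda(\Phi))=\pm\sqrt{\Sigma/9+1/3}\ \cup\{0\},$$
and, off the countable Dirichlet spectrum, $\lambda\in\sigma^\Phi$ if and only if $\Delta(\lambda)\in\sigma(Q_\Lambda(\Phi))$. Here $\Delta$ is the Hill discriminant.

So, up to countable sets, sets 1 and 2 are the preimages of $\Sigma$ under $9\Delta(\lambda)^2-3$ and $9\lambda^2-3$. These analytic maps cover $[-3,6]$ and are locally bi-Lipschitz off a discrete set. Hence both sets have the same Hausdorff and packing dimensions as $\Sigma$.

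The operator $H=W_{1,1}+W_{-1,-1}+W_{-1,1}+W_{1,-1}$ is also admissible, with $b(x)=2\cos2\pi(x+\alpha/2)$. Since $W_{-1,1}W_{1,1}=e^{4\pi i\alpha}W_{1,1}W_{-1,1}$, its spectrum is set 3 at frequency $2\alpha$. Finally, halving the frequency preserves both bounded type and (R), which says that the irrationality exponent is $2$. ∎

**Duality.** Let $X$ be the position operator and
$$H^{(y)}_x=e^{yX}H_xe^{-yX}=\sum h_{jk}e^{-ky}W_{jk}.$$
The entrywise conjugate pair $(\bar V,\bar U)$ satisfies the same relation as $(U,V)$. So there is an isometric antilinear automorphism exchanging $U$ and $V$, and it sends $W_{jk}$ to $W_{kj}$. For real $x,s$ it therefore sends $H_{x+is}$ to $H_x^{(2\pi s)}$, whose adjoint is $H_x^{(-2\pi s)}$. Thus
$$\|(H_{x+is}-z)^{-1}\|=\|(H_x^{(-2\pi s)}-z)^{-1}\|, \tag{1}$$
where the norm is $\infty$ if the inverse does not exist. Both sides are independent of $x$. From now on we translate $x$ so that $b(0)=0$.

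**Arithmetic.** Put $a_n=q_{n+1}/q_n$. Recall that $q_{n+2}\ge2q_n$ and $|q_n\alpha-p_n|<1/q_{n+1}$. For $N=q_n$, the points $j\alpha$ with $0\le j<N$ are $\frac1{2N}$-separated and $\frac2N$-dense modulo 1. Hence, for a $1$-periodic $f\ge0$ and an interval $\Omega$,
$$\int_\Omega\sum_{j=0}^{N-1}f(x+j\alpha)\,dx\quad\begin{cases}\le\int_0^1f&\text{if }|\Omega|\le 1/(2N),\\ \ge\int_0^1f&\text{if }|\Omega|\ge4/N.\end{cases} \tag{2}$$

## 3. Transmission amplitudes

Write $G=G_x(z)=(H_x-z)^{-1}$. For $\Lambda\subset\mathbb Z$, let $P_\Lambda$ be the coordinate projection and $H_\Lambda$ the restriction of $H_x$ to $\Lambda$. For real $x$, $z=E+ir$ with $r>0$, and integers $j\le k$, define
$$t(j,k)=t_x(j,k;z)=r\|P_{\le j}GP_{>k}\|\le1 .$$
This quantity decreases when $[j,k]$ is enlarged. It vanishes if $b_l=0$ for some $l\in[j,k]$. Also $t_{x+\alpha}(j,k)=t_x(j+1,k+1)$.

When working at a fixed real $x$, we conjugate by a diagonal unitary to make all $b_l\ge0$. This does not change norms of blocks of $G$, and it makes $G$ symmetric.

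Outside a countable set of $x$, which we ignore, all $b_l>0$. Then $G(j,k)=u_-(j)u_+(k)$ for $j\le k$. Here $u_\pm$ are the solutions of $H_xu=zu$ that are square summable at $\pm\infty$, normalized to have Wronskian $1$. Put $w_j^-=\|P_{\le j}u_-\|$ and $w_k^+=\|P_{>k}u_+\|$. Then
$$t(j,k)=r\,w_j^-w_k^+ . \tag{3}$$
Define
$$\gamma^-(x)=\log\frac{w_1^-}{w_0^-}\ge0,\qquad\gamma^+(x)=\log\frac{w_0^+}{w_1^+}\ge0,\qquad L(z)=\int\log|z-\lambda|\,d\mu(\lambda)-\int_0^1\log|b| .$$

**Lemma 3.**

- (a) Let $j<k$, $D(z)=\det(H_{(j,k]}-z)$, and $z'=E+ir'$ with $0<r'\le r$. Then
$$t_x(j,k;z')\,|D(z')|\le(r/r')^5\,t_x(j,k;z)\,|D(z)|.$$
- (b) (Thouless formula.) $\int_0^1\gamma^\pm\,dx=L(z)$, and $\int_0^1\log t_x(0,k;z)\,dx\le-kL(z)$.
- (c) Given $x$ and $z$, there is a Poisson integral $\varphi$ of a finite positive measure such that $\varphi\ge t_x(0,0;\cdot)$ on the upper half-plane, with equality at $z$.

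*Proof.* Let $G^-$ and $G^+$ be the resolvents of $H_{\le j}$ and $H_{>k}$. Put $m^-=G^-(j,j)$ and $m^+=G^+(k+1,k+1)$. The resolvent identity gives
$$P_{\le j}GP_{>k}=b_jb_k\,G(j+1,k)\;G^-e_j\otimes G^+e_{k+1}.$$
Also $r\|G^-e_j\|^2=\operatorname{Im}m^-$ and $r\|G^+e_{k+1}\|^2=\operatorname{Im}m^+$.

Let $g_1=(H_{(j,k]}-z)^{-1}(j+1,j+1)$ and $g_2=(H_{\le k}-z)^{-1}(k,k)$. The Schur complement formula and Cramer's rule give
$$|G(j+1,k)|=\frac{b_{j+1}\cdots b_{k-1}}{|D|\,|1-b_j^2m^-g_1|\,|1-b_k^2m^+g_2|}.$$
With $f_1=b_j^2g_1-1/m^-$ and $f_2=b_k^2g_2-1/m^+$, we obtain
$$t(j,k)\,|D|=b_j\cdots b_k\,\frac{\sqrt{\operatorname{Im}m^-\operatorname{Im}m^+}}{|m^-m^+f_1f_2|}. \tag{4}$$
The four functions $m^\pm,f_1,f_2$ map the upper half-plane to itself. By the Schwarz–Pick lemma, their moduli and imaginary parts change by a factor at most $r/r'$ between $z$ and $z'$. This proves (a).

For fixed $z$, the fraction in (4) is bounded above and below uniformly in $x,j,k$. So $\log t_x(0,k)$ is integrable for $k\ge1$, and by monotonicity for $k=0$. The normalized eigenvalue counting measures of $H_{(0,k]}$, averaged over $x$, converge to $\mu$. Hence $k^{-1}\int_0^1\log t_x(0,k)\,dx\to-L(z)$. On the other hand, (3) gives
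$$\log t(0,k)=\log t(0,0)-\sum_{l=0}^{k-1}\gamma^+(x+l\alpha)=\log t(k,k)-\sum_{l=0}^{k-1}\gamma^-(x+l\alpha).$$
Integrating proves (b).

For (c), take $j=k=0$ in the definition of $m^\pm$, and let $\mathcal G$ be the compression of $G$ to $\{0,1\}$. Then $\mathcal G^{-1}=\begin{pmatrix}1/m^-&b_0\\ b_0&1/m^+\end{pmatrix}$ and $\operatorname{Im}\mathcal G=-\mathcal G\operatorname{Im}(\mathcal G^{-1})\mathcal G^*$. Consequently
$$t(0,0)=\frac{b_0\sqrt{\operatorname{Im}m^-\operatorname{Im}m^+}}{|1-b_0^2m^-m^+|}=b_0\sqrt{\det\operatorname{Im}\mathcal G}=\min_{Q>0,\ \det Q=1}\frac{b_0}2\operatorname{tr}(Q\operatorname{Im}\mathcal G).$$
Take the $Q$ that is optimal at $z$, and put $\varphi=\frac{b_0}2\operatorname{tr}(Q\operatorname{Im}\mathcal G)$. ∎

By (b), $L$ is a nonnegative harmonic function on $\mathbb C\setminus\Sigma$. In particular, $\mu$ has no atoms. Put
$$\rho(E+ir)=\int\frac{r^2\,d\mu(\lambda)}{(\lambda-E)^2+r^2}=\int_0^1r\operatorname{Im}G_x(0,0)\,dx=r\,\partial_rL(E+ir).$$
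This definition and Harnack's inequality give
$$\tfrac12\mu([E-r,E+r])\le\rho(E+ir)\le L(E+ir),\qquad L(E+ir)/r\ \text{ is nonincreasing in }r. \tag{5}$$

Fix $\kappa=1/100$. We need a form of Cartan's estimate.

**Lemma 4.** Let $F$ be holomorphic and operator valued on $|\operatorname{Im}x|<\kappa/(2\pi N)$, with $\|F\|\le2$. Suppose that $\|F(x_0)\|\ge e^{-M}$, where $x_0\in\mathbb R$ and $M\ge1$. Then
$$N\int_{x_0-3/N}^{x_0+3/N}\|F\|^{-c/M}dx\le C,\qquad N\int_{x_0-3/N}^{x_0+3/N}\log\frac1{\|F\|}\,dx\le CM .$$

*Proof.* Choose unit vectors $\phi,\psi$ such that $f=\langle\phi,F\psi\rangle$ satisfies $|f(x_0)|\ge e^{-M}/2$. Map the strip conformally to the unit disc, sending $x_0$ to $0$ and the interval of integration to a fixed compact real segment.

By Jensen's formula, $f$ has at most $CM$ zeros $\zeta_l$ in a fixed smaller disc containing this segment in its interior. Divide by their Blaschke product and apply Harnack's inequality. This gives $|f(\zeta)|\ge e^{-CM}\prod_l|\zeta-\zeta_l|$ on the segment. Hölder's inequality now gives the first bound, and Jensen's inequality gives the second. ∎

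## 4. The scale attached to an energy

For $E\in\Sigma$ define
$$\varepsilon_n(E)=\inf\Big\{\varepsilon>0:\ r\|(H^{(y)}_x-E-ir)^{-1}\|\le2\ \text{ for all }r\ge\varepsilon\text{ and }|y|\le\kappa/q_n\Big\}.$$
This is nonincreasing in $n$. Since $\|H^{(y)}_x\|\le4\|H\|$, we have $\varepsilon_n\le10\|H\|$.

The map $T\mapsto\|T^{-1}\|^{-1}$ is continuous. So $\varepsilon_n$ is lower semicontinuous. Also, if $\varepsilon_n(E)>0$, the defining inequality holds at $r=\varepsilon_n(E)$, with equality for some $y$.

Let $N=q_n$ and $r\ge\varepsilon_n(E)$, with $r>0$. By (1) and Cauchy's estimate,
$$\begin{gathered}x\mapsto rG_x(E+ir)\ \text{ is holomorphic and bounded by 2 on }|\operatorname{Im}x|<\kappa/(2\pi N),\\ \|rG_x-rG_{x'}\|\le CN|x-x'|\quad\text{for real }x,x'.\end{gathered} \tag{6}$$
Moreover, for $|y|\le\kappa/N$, the entries of $(H_x^{(y)}-E-ir)^{-1}$ are $e^{y(j-k)}G(j,k)$. This holds for large $r$ by the Neumann series, and then along the whole ray by analytic continuation.

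**Proposition 5.** Let $E\in\Sigma$, $N=q_n$, $\varepsilon=\varepsilon_n(E)$ and $z=E+i\varepsilon$. Then $\varepsilon>0$, and:

- (a) $\rho(E+ir)\ge c/N$ for all $r\ge\varepsilon$.
- (b) $c/N\le L(z)\le C/N$.
- (c) There is an absolute $c_0\in(0,1]$ such that, for every real $x_1$,
$$N\int_{|x-x_1|\le1/N}t_x(0,3N;z)^{-c_0}\,dx\le C .$$
In particular, $t_x(0,3N;z)\ge c$ on at least half of $[-1/N,1/N]$.
- (d) For $\Lambda=(0,15N]$ and every real $x$,
$$\sum_{\lambda\in\sigma(H_\Lambda)}\frac{\varepsilon^2}{|\lambda-z|^2}\le C,\qquad\sum_{j\in\Lambda}\varepsilon\operatorname{Im}G_x(z)(j,j)\le C .$$

*Proof.* Let $r\ge\varepsilon$ with $r>0$. Let $P_l$ be the projection onto $(lN,(l+1)N]$. Put $G_{[l]}=\sum_{l'}P_{l'}GP_{l'+l}$, and $\tau_l=\sup_xt_x(0,lN)$ for $l\ge0$. The weighted resolvent bound gives $\tau_l\le2e^{-\kappa l}$. Also $\|rG_{[l]}\|\le\tau_{|l|-1}$ for $l\ne0$.

**(a)** Put $s=\sup_x\|rG_xP_0\|$. Since $E\in\Sigma$,
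$$1=\|rG\|\le\sum_{l\in\mathbb Z}\min\big(s,\,2e^{-\kappa(|l|-1)}\big).$$
So $s\ge c$. By (6), there is an interval $\Omega$ with $c/N\le|\Omega|\le1/(2N)$ on which
$$c\le\|rG_xP_0\|_{HS}^2=\sum_{j=1}^Nr\operatorname{Im}G_x(j,j). \tag{7}$$
Integrating over $\Omega$ and using (2) gives (a). If $\varepsilon$ were $0$, then $\mu$ would have an atom at $E$. So $\varepsilon>0$.

**(b)** The lower bound follows from (a) and (5). For the upper bound take $r=\varepsilon$. For some $|y|\le\kappa/N$ we have $\|e^{yX}\varepsilon Ge^{-yX}\|=2$, whereas $\|\varepsilon G\|=1$. Estimating the difference block by block gives
$$1\le\sum_{l\in\mathbb Z}\big(e^{\kappa(|l|+2)}-1\big)\|\varepsilon G_{[l]}\|\le\frac12+2\sum_{l\ge2}e^{\kappa(l+3)}\tau_l .$$
Hence $t_{x_0}(0,lN)\ge e^{-2l}$ for some $l\ge2$ and some $x_0$.

For $0\le j<N$ we have $t_{x+j\alpha}(0,(l-1)N)\ge t_x(0,lN)$. Lemma 3(b), (2) and Lemma 4 therefore give
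$$(l-1)NL(z)\le\int_0^1\log\frac1{t_x(0,(l-1)N)}\,dx\le N\int_{|x-x_0|\le3/N}\log\frac1{t_x(0,lN)}\,dx\le Cl .$$

**(c)** Again take $r=\varepsilon$. The formula for $G$ gives $\|GP_0\|_{HS}^2\le2(w_N^-w_0^+)^2$. So (7) implies $\varepsilon w_N^-w_0^+\ge c$ on $\Omega$. By (3),
$$t_x(0,4N)=\varepsilon w_N^-w_0^+\exp\Big(-\sum_{j=0}^{N-1}\gamma^-(x+j\alpha)-\sum_{j=0}^{4N-1}\gamma^+(x+j\alpha)\Big).$$
By (2) and (b), the two sums together have average at most $5L(z)/|\Omega|\le C$ over $\Omega$. Hence $t_{x_0}(0,4N)\ge c$ for some $x_0$.

Given $x_1$, choose $0\le j<N$ with $x_1-j\alpha$ within $2/N$ of $x_0$ modulo 1. Since $t_x(0,3N)\ge t_{x-j\alpha}(0,4N)$, Lemma 4 gives (c).

**(d)** Let $r\ge\varepsilon$, $\zeta=E+ir$, and $T_x=r\operatorname{Im}(P_\Lambda G_x(\zeta)P_\Lambda)\ge0$. The difference $P_\Lambda GP_\Lambda-(H_\Lambda-\zeta)^{-1}$ has rank at most $2$ and norm at most $2/r$.

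Suppose $H_\Lambda$ has $l$ eigenvalues in $[E-r,E+r]$. Then $T_x$ has at least $l-4$ eigenvalues that are at least $1/2$. By (6), $\operatorname{tr}T_{x'}\ge(l-4)/4$ for $|x'-x|\le c/N$. Integrating in $x'$, and using (2), (5) and (b), we get
$$l\le4+CN\rho(\zeta)\le Cr/\varepsilon .$$
Summing over dyadic $r$ gives the first bound in (d). The two sums in (d) differ by at most $4$. ∎

## 5. A local length estimate

We first record three consequences of Proposition 5. Let $E,E'\in\Sigma$, $K\ge1$ and $m\ge n$.

**(G1)** We have $\mu([E-K\varepsilon_n(E),E+K\varepsilon_n(E)])\le CK/q_n$. For some absolute $R\ge2$, the interval $I_n(E)=(E-R\varepsilon_n(E),E+R\varepsilon_n(E))$ has mass at least $c/q_n$.

The upper bound follows from (5) and Proposition 5(b). It implies that the complement of $I_n(E)$ contributes at most $C/(Rq_n)$ to $\rho(E+i\varepsilon_n(E))$. Proposition 5(a) then gives the lower bound.

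**(G2)** If $|E-E'|\le K\varepsilon_n(E)$, then $C_K^{-1}\le\varepsilon_n(E')/\varepsilon_n(E)\le C_K$.

Indeed, integrating Proposition 5(a) gives
$$L(E+ir)\ge\frac c{q_n}\log\frac r{\varepsilon_n(E)}\qquad(r\ge\varepsilon_n(E)). \tag{8}$$
Let $r$ be the larger of the two scales. By Harnack's inequality, both $L(E+ir)$ and $L(E'+ir)$ are at most $C_K/q_n$. Now apply (8) at $E$ and at $E'$.

**(G3)** $e^{-Cq_m/q_n}\le\varepsilon_m(E)/\varepsilon_n(E)\le Cq_n/q_m$.

This follows from Proposition 5(b), using (8) at level $m$ for the lower bound and (5) for the upper bound.

By (G2), there is an absolute $R^*\ge R$ such that $I_n^*(E)=(E-R^*\varepsilon_n(E),E+R^*\varepsilon_n(E))$ contains every $I_n(E')$ that meets $I_n(E)$.

An *$n$-packing* is a subset of $\Sigma$ whose intervals $I_n$ are pairwise disjoint. An *$n$-net* of $S\subset\Sigma$ is a maximal $n$-packing contained in $S$. The intervals $I_n^*$ of such a net cover $\bigcup_{E\in S}I_n(E)$. By (G1) and (G2), an $n$-packing has at most $Cq_n$ points, and an $m$-packing contained in $I_n^*(E)$ has at most $Cq_m/q_n$ points.

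Define
$$Y_n=q_n^2\varepsilon_n,\qquad\Xi_n=\int Y_n^{1/2}\,d\mu .$$
By (G1) and (G2), every $n$-net $\mathcal N$ of $\Sigma$ satisfies
$$c\,\Xi_n\le\sum_{E\in\mathcal N}\varepsilon_n(E)^{1/2}\le C\,\Xi_n. \tag{9}$$
Our goal is to show that $\Xi_n$ decays like a power of $q_n$.

**Lemma 6.** Let $m\ge n$ and $E\in\Sigma$, and let $\mathcal N\subset I_n^*(E)$ be an $m$-packing. Then
$$\sum_{E'\in\mathcal N}q_m\varepsilon_m(E')\le Cq_n\varepsilon_n(E),\qquad\int_{I_n^*(E)}Y_m\,d\mu\le Cq_n\varepsilon_n(E).$$

*Proof.* Put $\varepsilon=\varepsilon_n(E)$, $z=E+i\varepsilon$ and $z_{E'}=E'+i\varepsilon_m(E')$. By (G2), $\varepsilon_m(E')\le C\varepsilon$. Disjointness then gives $\sum\varepsilon_m(E')\le C\varepsilon$. So for the first bound we may assume that $q_m/q_n$ is large.

Fix $|x|\le1/q_m$. Since $b(0)=0$, we have $t_0(0,0;z)=0$, and (6) gives $t_x(0,0;z)\le Cq_n/q_m$. Let $\varphi$ be the majorant from Lemma 3(c), so that $\varphi(z)\le Cq_n/q_m$.

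Let $\nu$ be the part of its measure lying within $2R^*\varepsilon$ of $E$. Then $\nu(\mathbb R)\le C\varepsilon\varphi(z)$. The rest of the measure contributes at most $C\varphi(z)$ to each $\varphi(z_{E'})$, and this is small.

Suppose that $t_x(0,0;z_{E'})\ge c$, with $c$ from Proposition 5(c). Then the Poisson integral of $\nu$ at $z_{E'}$ is at least $c/2$. So the Hardy–Littlewood maximal function of $\nu$ is bounded below on $I_m(E')$ by an absolute constant. The weak type inequality gives
$$\sum_{E'\in\mathcal N:\ t_x(0,0;z_{E'})\ge c}\varepsilon_m(E')\le C\nu(\mathbb R)\le C\varepsilon q_n/q_m .$$
By Proposition 5(c) at level $m$, each $E'$ occurs in this sum for at least half of the $x\in[-1/q_m,1/q_m]$. Averaging over $x$ proves the first bound.

The second bound follows by applying the first to an $m$-net of $\Sigma\cap I_n^*(E)$ and using (G1) and (G2). ∎

By the Cauchy–Schwarz inequality, every Borel set $S\subset I_n^*(E)$ satisfies
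$$\int_SY_m^{1/2}\,d\mu\le C\,(q_n\mu(S))^{1/2}\varepsilon_n(E)^{1/2}. \tag{10}$$
Summing over an $n$-net and using (9) gives
$$\Xi_m\le C\,\Xi_n\qquad(m\ge n). \tag{11}$$

## 6. A long run of bounded partial quotients

**Lemma 7.** For $A\ge2$ and $0<\theta<1/2$ there is $M=M(A,\theta)$ with the following property. If $a_k\le A$ for $n\le k<n+M$, then for every $E\in\Sigma$ there is $E'\in\Sigma$ with
$$|E'-E|\le\varepsilon_n(E),\qquad Y_{n+M}(E')\le\theta\,Y_n(E).$$

*Proof.* We first find gaps. By Lemma 6 there is an absolute $M_0$ with the following property. For $e\in\Sigma$ and $n\le k\le n+M-M_0$, the set $\Sigma\cap I_k(e)$ is covered by at most $CA^{M_0}$ intervals $I^*_{k+M_0}$, of total length at most $\varepsilon_k(e)/2$. Therefore:

$(*)$ Every interval of length $\varepsilon_k(e)$ in $I_k(e)$ contains an interval of length $c_A\varepsilon_k(e)$ disjoint from $\Sigma$.

Apply $(*)$ to $(E-\varepsilon_n(E),E)$, and let $E'$ be the first point of $\Sigma$ to the right of the resulting gap. Then $|E'-E|\le\varepsilon_n(E)$, and $(E'-\ell,E')$ misses $\Sigma$, where $\ell=c_A\varepsilon_n(E)$.

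Put $k_j=n+jM_1$ and $r_j=\varepsilon_{k_j}(E')$. By (G2) and (G3), we can choose $M_1=M_1(A)\ge M_0$ so that $r_1\le\ell/32$ and $r_{j+1}\le r_j/4$. We take $M=j_*M_1$, with $j_*$ chosen below.

For $1\le j<j_*$, statement $(*)$ gives a gap of length $c_Ar_j$ in $(E'+r_j,E'+2r_j)$. On its middle half we have $L\ge c_A/q_{k_j}$. This follows from Proposition 5(b) at $E'+ir_j$ and Harnack's inequality in $\mathbb C\setminus\Sigma$.

The function $u(\zeta)=L(E'+\zeta^2)$ is nonnegative and harmonic in the half-disc $\{|\zeta|<\sqrt\ell,\ \operatorname{Im}\zeta>0\}$. Its boundary values are at least $c_A/q_{k_j}$ on a segment of length $c_A\sqrt{r_j}$ inside $[\sqrt{r_j},\sqrt{2r_j}]$. These segments are disjoint.

For $s$ real and $|\zeta|,|s|\le\sqrt\ell/4$, the Poisson kernel of the half-disc is
$$\frac{\operatorname{Im}\zeta}\pi\Big(\frac1{|\zeta-s|^2}-\frac\ell{|\ell-s\zeta|^2}\Big)\ge\frac{\operatorname{Im}\zeta}{2\pi|\zeta-s|^2}.$$
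Applying the minimum principle at $\zeta=e^{i\pi/4}\sqrt{r_j}$ gives, for $2\le j\le j_*$,
$$\frac C{q_{k_j}}\ge L(E'+ir_j)\ge c_A\sum_{1\le l<j}\frac1{q_{k_l}}\sqrt{\frac{r_j}{r_l}} .$$
So the numbers $y_j=Y_{k_j}(E')^{-1/2}$ satisfy $y_j\ge c_A\sum_{1\le l<j}y_l$. Hence $y_{j_*}\ge c_A(1+c_A)^{j_*-2}y_1$. Since $Y_{k_1}(E')\le CA^{2M_1}Y_n(E)$, it suffices to take $j_*$ large in terms of $A$ and $\theta$. ∎

**Proposition 8.** For every $A\ge2$ there is $M_*=M_*(A)$ such that $\Xi_{n+M_*}\le\frac12\Xi_n$ whenever $a_k\le A$ for $n\le k<n+M_*$.

*Proof.* Let $T\ge1$ and $\theta\in(0,1/2)$ be absolute constants, to be chosen. Put $M=M(A,\theta)$ and $M_*=M\lceil TA^M\rceil$. Let $k_j=n+jM$ and $\pi_j=q_{k_j}/q_{k_{j+1}}$, so that $A^{-M}\le\pi_j\le1$ within the run. Let $j_*$ be the least index with $\sum_{j<j_*}\pi_j\ge T$. This sum is at most $T+1$, and $m:=k_{j_*}\le n+M_*$. No constant $c$ or $C$ below depends on $A$, $M$, $T$ or $\theta$.

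Fix $E_0\in\Sigma$ and put $S_0=\Sigma\cap I_n^*(E_0)$. Given $S_j$ with $j<j_*$, choose a $k_j$-net $\mathcal N_j$ of $S_j$. For each $E\in\mathcal N_j$, let $E'$ be the point given by Lemma 7 at level $k_j$. Since $\theta<1/2$ and $R\ge2$, we have $I_{k_{j+1}}(E')\subset I_{k_j}(E)$. Define
$$F_j=\bigcup_{E\in\mathcal N_j}I^*_{k_{j+1}}(E'),\qquad S_{j+1}=S_j\setminus F_j .$$

*The remaining set has small mass.* The open sets $O_j=\bigcup_{E\in S_j}I_{k_j}(E)$ decrease with $j$, and $\mu(O_j)\le C\,\#\mathcal N_j/q_{k_j}$. The intervals $I_{k_{j+1}}(E')$ are disjoint and lie in $O_j$. They miss $O_{j+1}$ by the defining property of $I^*$. Thus
$$\mu(O_j\setminus O_{j+1})\ge c\,\#\mathcal N_j/q_{k_{j+1}}\ge c\,\pi_j\,\mu(O_j).$$
It follows that $\mu(S_{j_*})\le Ce^{-cT}/q_n$.

*The removed sets carry little of $Y_m$.* Using Lemma 6, then Lemma 7, then Lemma 6 again,
$$\int_{F_j}Y_m\,d\mu\le C\sum_{E\in\mathcal N_j}q_{k_{j+1}}\varepsilon_{k_{j+1}}(E')\le C\theta\pi_j\sum_{E\in\mathcal N_j}q_{k_j}\varepsilon_{k_j}(E)\le C\theta\pi_j\,q_n\varepsilon_n(E_0).$$

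Now apply (10) on $S_{j_*}$, and the Cauchy–Schwarz inequality on $S_0\setminus S_{j_*}$. This gives
$$\int_{I_n^*(E_0)}Y_m^{1/2}\,d\mu\le C\Big(e^{-cT}+\sqrt{\theta(T+1)}\Big)\varepsilon_n(E_0)^{1/2}.$$
Sum over an $n$-net of $\Sigma$, and use (9) and (11):
$$\Xi_{n+M_*}\le C\Big(e^{-cT}+\sqrt{\theta(T+1)}\Big)\Xi_n .$$
Choose $T$ large and then $\theta$ small. ∎

## 7. One large partial quotient

In this section $N=q_n$ and $a=a_n$. When $a$ is large, the resolvent is nearly $N$-periodic. This prevents $\mu$ from concentrating on small intervals.

**Lemma 9.** Put $c_1=c_0/4$. For $E\in\Sigma$ and $a^{-1/2}\le s\le1$,
$$\rho(E+is\varepsilon_n(E))\le Cs^{c_1}/N .$$

*Proof.* Put $\varepsilon=\varepsilon_n(E)$, $z=E+i\varepsilon$, $r=s\varepsilon$, $z'=E+ir$ and $k=\lceil s^{-c_1}\rceil$. Let $\Lambda_l=(lN,(l+1)N]$, with projection $P_l$. Then
$$N\rho(z')=\int_0^1f(x)\,dx,\qquad f(x)=\sum_{j\in\Lambda_0}r\operatorname{Im}G_x(z')(j,j).$$
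Each term of $f$ increases with $r$, so $f\le C$ by Proposition 5(d).

Call $x$ *good* if $t_x(lN,(l+2)N;z)\ge\sqrt s$ for all $0\le l<2k$. By Proposition 5(c), the other $x\in[0,1]$ have measure at most $Cks^{c_0/2}\le Cs^{c_1}$. So it suffices to show that $f(x)\le Cs^{c_1}$ for good $x$.

Let $\omega=u_-\otimes u_+-u_+\otimes u_-$. For $j<j'$, the three-term recurrence gives, at spectral parameter $\zeta$,
$$|\omega(j,j')|=\frac{|\det(H_{(j,j')}-\zeta)|}{b_j\cdots b_{j'-1}} .$$
The determinant has only real zeros, so this expression is nondecreasing in $\operatorname{Im}\zeta>0$.

Let $\delta_l$ be the Hilbert–Schmidt norm of $r\omega(z')$ restricted to $\Lambda_l\cup\Lambda_{l+1}$. By (3), at $z$ we have $\varepsilon w^-_{j'}w^+_j\cdot t(j,j')=t(j,j)\,t(j',j')\le1$. Hence, for $0\le l<2k$,
$$\delta_l\le2s\,\varepsilon\,w^-_{(l+2)N}(z)\,w^+_{lN}(z)\le\frac{2s}{t_x(lN,(l+2)N;z)}\le2\sqrt s .$$

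From now on $u_\pm$ and $G$ are taken at $z'$. Put $\xi_l=\|P_lu_-\|$, $\eta_l=\|P_lu_+\|$ and $g_l=r\xi_l\eta_l$. Then $f(x)\le g_0$. Each entry of $G-u_-\otimes u_+$ is either $0$ or the corresponding entry of $-\omega$. Therefore
$$\big|\,r\|P_{l'}GP_{l'}\|-g_{l'}\big|\le\delta_l\quad(l'=l,\ l+1),\qquad|r\xi_l\eta_{l+1}-r\eta_l\xi_{l+1}|\le\delta_l. \tag{12}$$

Next we use approximate periodicity. We have $G_x(z')-G_{x'}(z')=B_x(G_x(z)-G_{x'}(z))B_{x'}$, where $B_x=(H_x-z)G_x(z')$ has norm at most $1/s$. Take $x'=x+N\alpha-p_n$. By (6),
$$r\|G_x(z')-G_{x+N\alpha}(z')\|\le\frac C{as}\le Cs .$$
Together with (12), this gives $\delta_l\le\delta$ and $|g_{l+1}-g_l|\le\delta$ for $0\le l<2k$, where $\delta=C\sqrt s$.

The two numbers $r\xi_l\eta_{l+1}$ and $r\eta_l\xi_{l+1}$ have product $g_lg_{l+1}$ and differ by at most $\delta$. Hence $r\xi_l\eta_{l+1}\ge g_l-2\delta$, that is,
$$\eta_{l+1}/\eta_l\ge1-2\delta/g_l .$$
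Suppose that $g_0\ge16k\delta$. Then $g_l\ge g_0/2$ and $\eta_{l'}\ge\eta_l/2$ for $0\le l\le l'<2k$. So $r\xi_l\eta_{l'}\ge g_0/4$, and
$$1\ge t_x(kN,kN;z')^2\ge\sum_{0\le l<k\le l'<2k}(r\xi_l\eta_{l'})^2\ge k^2g_0^2/16 .$$
In every case, therefore, $g_0\le\max(16k\delta,\,4/k)\le Cs^{c_1}$. ∎

**Proposition 10.** There is an absolute $c_2>0$ such that $\Xi_{n+1}\le Ca_n^{-c_2}\,\Xi_n$.

*Proof.* By (11) we may assume that $a$ is large. Call $E\in\Sigma$ *wide* if $\varepsilon_{n+1}(E)\ge a^{-3}\varepsilon_n(E)$. At all other energies $Y_{n+1}\le Y_n/a$, so they contribute at most $a^{-1/2}\Xi_n$ to $\Xi_{n+1}$.

Let $E$ be wide. Put $\varepsilon=\varepsilon_n(E)$, $z=E+i\varepsilon$, $z'=E+i\varepsilon_{n+1}(E)$, $\Lambda=(0,15N]$ and $\Omega=[-1/q_{n+1},1/q_{n+1}]$.

The function $x\mapsto\varepsilon P_{\le0}G_x(z)P_{>15N}$ vanishes at the sixteen distinct points $x=-l(N\alpha-p_n)$, $0\le l\le15$, because $b_{lN}=0$ there. These points have modulus at most $15/(aN)$. By (6) and the Schwarz lemma,
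$$t_x(0,15N;z)\le Ca^{-16}\qquad(x\in\Omega).$$
On the other hand, Proposition 5(c) at level $n+1$ gives $t_x(0,15N;z')\ge c$ on at least half of $\Omega$. For these $x$, Lemma 3(a) yields
$$\left|\frac{\det(H_\Lambda-z)}{\det(H_\Lambda-z')}\right|\ge c\,a^{-15}a^{16}=ca .$$
If $\operatorname{dist}(E,\sigma(H_\Lambda))\ge s\varepsilon$ with $s\le1$, then by Proposition 5(d) the logarithm of the left side is at most
$$\frac12\sum_{\lambda\in\sigma(H_\Lambda)}\log\Big(1+\frac{\varepsilon^2}{(\lambda-E)^2}\Big)\le C\log\frac2s\,\sum_{\lambda\in\sigma(H_\Lambda)}\frac{\varepsilon^2}{|\lambda-z|^2}\le C\log\frac2s .$$
Take $s=a^{-c_3}$ with a small absolute $c_3\le1/2$. For large $a$ the two estimates are incompatible. So, for at least half of the $x\in\Omega$, our wide energy belongs to
$$Z_x=\{E\in\Sigma:\ \operatorname{dist}(E,\sigma(H_\Lambda))<s\,\varepsilon_n(E)\}.$$

Now fix $E_0\in\Sigma$ and $x\in\Omega$. The eigenvalues responsible for points of $Z_x\cap I_n^*(E_0)$ lie within $C\varepsilon_n(E_0)$ of $E_0$. By Proposition 5(d) there are at most $C$ of them. By (G2), all the points belonging to one eigenvalue lie within $Cs\,\varepsilon_n(E_1)$ of any one such point $E_1$. Lemma 9 and (5) therefore give
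$$\mu(Z_x\cap I_n^*(E_0))\le Cs^{c_1}/N .$$
By Fubini's theorem, the wide energies in $I_n^*(E_0)$ also have mass at most $Cs^{c_1}/N$. By (10), they contribute at most $Cs^{c_1/2}\varepsilon_n(E_0)^{1/2}$ to $\Xi_{n+1}$. Summing over an $n$-net and using (9) completes the proof. ∎

## 8. Proof of Theorem 2

**Decay of $\Xi_n$.** Let $C_0\ge1$ be a constant valid in both (11) and Proposition 10. Fix $A\ge2$ with $C_0^2A^{-c_2/2}\le1/2$. Let $M_*=M_*(A)$ and
$$\beta=\min\Big(\frac{c_2}2,\ \frac{\log2}{M_*\log A}\Big).$$
All of these constants are absolute. Given $n$, define $n'>n$ as follows.

- If $a_k\le A$ for all $n\le k<n+M_*$, put $n'=n+M_*$. Then $\Xi_{n'}\le\frac12\Xi_n$ by Proposition 8, and $q_{n'}/q_n\le A^{M_*}$.
- Otherwise let $k\ge n$ be the first index with $a_k>A$, and put $n'=k+1$. Then $\Xi_{n'}\le C_0^2a_k^{-c_2}\Xi_n\le\frac12a_k^{-c_2/2}\Xi_n$, and $q_{n'}/q_n\le A^{M_*}a_k$.

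In both cases $q_{n'}^\beta\Xi_{n'}\le q_n^\beta\Xi_n$. For $n\le m<n'$ we have $q_m\le A^{M_*}q_n$ and $\Xi_m\le C_0\Xi_n$. Iterating from $\Xi_0\le C\|H\|^{1/2}$ gives
$$\Xi_n\le C\|H\|^{1/2}q_n^{-\beta}\qquad\text{for all }n .$$
By (9), the intervals $I_n^*$ of an $n$-net of $\Sigma$ form the required cover.

**Hausdorff dimension.** Every $n$-packing $\mathcal N$ extends to an $n$-net of $\Sigma$. So for $0<s<1/2$, Hölder's inequality gives
$$\sum_{E\in\mathcal N}\varepsilon_n(E)^s\le(Cq_n)^{1-2s}(C\,\Xi_n)^{2s}\le C_H\,q_n^{1-s/d},\qquad d=\frac1{2+2\beta}. \tag{13}$$
By (G3), $\sup_\Sigma\varepsilon_n\to0$. Taking $s=d$ shows that $\Sigma$ has finite $d$-dimensional Hausdorff measure.

**Box dimension.** By (G2) and the finiteness of nets, $r_0:=\inf_\Sigma\varepsilon_0>0$. For $0<r<r_0$, the sets
$$S_n=\{E\in\Sigma:\ \varepsilon_{n+1}(E)<r\le\varepsilon_n(E)\}$$
partition $\Sigma$. Fix $s\in(d,1/2)$. By (13), an $n$-net of $S_n$ has at most $C_Hr^{-s}q_n^{1-s/d}$ points. An $(n+1)$-net of $S_n$ has at most $Cq_{n+1}/q_n$ times as many, and its intervals $I_{n+1}^*$ have length at most $Cr$. Hence $\Sigma$ is covered by at most
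$$C_H\,r^{-s}\sum_nq_{n+1}\,q_n^{-s/d}$$
intervals of length $Cr$. Under (R) the series converges. Letting $s\downarrow d$ gives $\overline{\dim}_B\Sigma\le d$.

**Bounded type.** Suppose that $a_n\le A'$ for all $n$. For $E\in S_n$, (G3) and (G1) give
$$r>e^{-CA'(n+1)}r_0,\qquad\mu([E-r,E+r])\le C/q_n\le C\,2^{-n/2}.$$
Thus $\mu([E-r,E+r])\le C(r/r_0)^{c/A'}$ for all $E\in\Sigma$ and $r<r_0$. So $\mu$ is Hölder continuous, and the mass distribution principle gives $\dim_H\Sigma\ge c/A'$. ∎
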